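\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thma}{Theorem A}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\tef}{transcendental entire function}
\newcommand\qfor{\quad\text{for }}
\begin{document}

\title[Commuting entire functions and the fast escaping set]{Commuting entire functions and the levels of the fast escaping set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two commuting {\tef}s have a common iterate if and only if they have the same escaping set. For this it is enough that one repelling periodic point of the first function fails to escape under the second. We deduce that, for every {\tef} $h$ and all but countably many $a$, each {\tef} that commutes with $ah$ shares an iterate with $ah$. The main tool is a rigidity theorem for local symmetries of fast escaping sets and Julia sets. It also shows that only countably many {\tef}s can share a Julia set other than the plane.
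\end{abstract}
\maketitle

\section{Introduction}
Let $f:\C\to\C$ be a {\tef}, with iterates $f^n$. We write $F(f)$ for its \emph{Fatou set}, the largest open set in which the iterates form a normal family, and $J(f)=\C\setminus F(f)$ for its \emph{Julia set}; see \cite{Ber93} for background. The \emph{escaping set} $I(f)$ consists of the points whose orbits tend to infinity.

The \emph{fast escaping set} $A(f)$ is the part of $I(f)$ where escape is as quick as the maximum modulus $M(r,f)=\max_{|z|=r}|f(z)|$ allows. Fix $R>0$ with $M(r,f)>r$ for $r\geq R$, and let $M^n(\cdot,f)$ be the $n$th iterate of $M(\cdot,f)$. We define the \emph{level} of a point $z$ to be
\begin{equation}
\label{level}
\ell(z)=\inf\{j\in\Z : |f^n(z)|<M^{n+j}(R,f) \text{ for all large } n\}\in\Z\cup\{-\infty\}.
\end{equation}
Then $A(f)=\{z:\ell(z)>-\infty\}$. This set is due to Bergweiler and Hinkkanen \cite{BH}, and its division into levels to Rippon and Stallard \cite{RS}.

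One of the first uses of $A(f)$ was in the study of \emph{commuting} functions, that is, pairs with $f\circ g=g\circ f$. Such a pair satisfies $J(f)=J(g)$ if neither function has a fast escaping Fatou component \cite{BH}, or even if neither has a simply connected one \cite{BRS}. Components of the latter kind were constructed by Bergweiler \cite{Ber11}, and Sixsmith \cite{Six} showed that they can occur when no Fatou component is multiply connected.

Behind these results lies the older problem of finding all commuting pairs. For rational maps of degree at least two this was solved by Julia, Fatou and Ritt \cite{Julia,Fatou,Ritt}; see also Eremenko \cite{Er}. Apart from power maps, Chebyshev polynomials and Latt\`es maps, two commuting rational maps have a \emph{common iterate}, meaning that $f^m=g^n$ for some $m,n\in\N$. For {\tef}s, Baker showed that only countably many functions commute with a given one \cite{Ba62,Ba68}, and these functions have been determined for special classes \cite{Ba58,Ng}. The question of when commuting functions have the same escaping set is studied in \cite{KK} for pairs of the form $g=af^p+b$. A recent survey is \cite{Kumar}.

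A common iterate need not exist. The functions
\begin{equation}
\label{example}
f(z)=z+\sin z,\qquad g(z)=z+\sin z+2\pi
\end{equation}
commute, but $0$ is a repelling fixed point of $f$ while $g^n(0)=2\pi n$. Our main result says that escape of this kind is the only obstruction. It makes no assumption on growth, singular values or Fatou components.

\begin{theo}
\label{T1}
Let $f$ and $g$ be commuting {\tef}s. Then the following are equivalent.
\begin{itemize}
\item[(a)] $f$ and $g$ have a common iterate.
\item[(b)] $I(f)=I(g)$.
\item[(c)] $f$ and $g$ have the same periodic points.
\item[(d)] Some repelling periodic point of $f$ does not lie in $I(g)$.
\end{itemize}
\end{theo}

Commuting polynomials of degree at least two always satisfy (b) and (d). So Theorem~\ref{T1} shows that the exceptional pairs of the classical theory, such as $z^2$ and $z^3$, have no transcendental counterpart. Condition (d) is very weak, as the next result shows.

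\begin{theo}
\label{T2}
Let $h$ be any {\tef}. Then there is a countable set $E\subset\C$, containing $0$, with the following property. If $a\notin E$, then every {\tef} that commutes with $ah$ has a common iterate with $ah$.
\end{theo}

By (\ref{example}), we cannot always take $E=\{0\}$. Our method also applies to functions that are only assumed to have the same Julia set. This problem was considered by Baker and Eremenko \cite{BE} and, for rational maps, by Levin \cite{Levin} and by Levin and Przytycki \cite{LP}. Recall that $f$ is \emph{hyperbolic} if the closure of the union of the orbits of its singular values is a compact subset of $F(f)$.

\begin{theo}
\label{T3}
Let $f$ be a {\tef} with $J(f)\neq\C$, and let $\mathcal{G}$ be the set of {\tef}s $g$ with $J(g)=J(f)$.
\begin{itemize}
\item[(a)] The set $\mathcal{G}$ is countable.
\item[(b)] If $g\in\mathcal{G}$ and some repelling periodic point of $f$ is periodic under $g$, then $f$ and $g$ have a common iterate.
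\item[(c)] If $f$ is hyperbolic and $g\in\mathcal{G}$, then $f^N\circ g^n=f^{N+m}$ for some $N,m,n\in\N$.
\end{itemize}
\end{theo}

In (c) there need not be a common iterate; take $f(z)=\frac12\sin z$ and $g=f+2\pi$.

All three theorems rest on a single rigidity statement. By a \emph{pseudogroup} we mean a family of univalent functions, each defined on a domain in $\C$, that is closed under restriction to subdomains, under inversion, and under composition wherever this is defined.

\begin{theo}
\label{T4}
Let $f$ be a {\tef}, and let $\PP$ be a pseudogroup containing all univalent restrictions of $f$. Suppose that one of the following holds.
\begin{itemize}
\item[(i)] There is $C\geq0$ such that, for each $\sigma:U\to\C$ in $\PP$, there is $\kappa\in\Z$ with
\begin{equation}
\label{shift}
\ell(z)+\kappa-C\leq\ell(\sigma(z))\leq\ell(z)+\kappa+C,\qfor z\in U.
\end{equation}
\item[(ii)] $J(f)\neq\C$, and $\sigma^{-1}(J(f))=U\cap J(f)$ for each $\sigma:U\to\C$ in $\PP$.
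\end{itemize}
If maps $\sigma_k\in\PP$ tend to the identity locally uniformly in a domain that meets $J(f)$, then $\sigma_k$ is the identity for all large $k$.
\end{theo}

Case (ii) is a transcendental version of Levin's theorem on symmetries of Julia sets \cite{Levin}. Case (i) is the one needed for commuting functions, and it allows $J(f)=\C$.

We do not obtain a complete classification of commuting pairs. It is natural to expect that, when (d) fails, $f^m-g^n$ is constant for some $m,n\in\N$, as in (\ref{example}). This is not proved here. Lemma~\ref{multipliers} gives a strong restriction on such pairs.

\section{The plan of the proof}
\label{Splan}
We begin with an informal account of the proof of Theorem~\ref{T1}. Condition (d) yields a common periodic point, near which iterates of $f$ and $g$ are simultaneously conjugate to linear maps $w\mapsto\lambda w$ and $w\mapsto\mu w$. If there is no common iterate, then the products $\lambda^m\mu^n$, $m,n\in\Z$, accumulate at $1$. So there are branches of $f^m\circ g^n$ arbitrarily close to the identity. This much goes back to Julia and Fatou.

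To go further we need an object that is preserved by these branches and by their limits. For rational maps Eremenko \cite{Er} used the measure of maximal entropy, which is not available here. We use the fast escaping set of the composition $f\circ g$. This set is not closed, but we show that each branch shifts its levels by a constant, up to an error that is the same for all branches. That is enough to pass to the limit.

Next we rescale at a repelling periodic point, in the spirit of \cite{Er,Levin}, and find that in a linearising coordinate the fast escaping set is a union of parallel lines. This forces the linearising function to have finite order, which is impossible for a transcendental map.

The paper is arranged as follows. The estimate on levels is proved in Section~\ref{S1}, and Theorem~\ref{T4} in Section~\ref{S2}. Theorems~\ref{T1}, \ref{T2} and \ref{T3} are proved in Sections~\ref{S3}, \ref{S4} and \ref{S5} respectively.

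We write $D_r=\{z:|z|<r\}$, and we use the following known facts. For (a)--(c) see \cite{Ber93}; part (a) is due to Baker \cite{Ba68}, and the statement on arcs to T\"opfer \cite{Top}. For (d) see \cite{BH,RS}. Part (e) is the classical theorem of Poincar\'e.

\begin{thma}
Let $f$ be a {\tef}.
\begin{itemize}
\item[(a)] Repelling periodic points are dense in $J(f)$.
\item[(b)] The set $J(f)$ is non-empty, perfect and completely invariant, and contains no isolated Jordan arc. If $J(f)\neq\C$, then $J(f)$ has empty interior.
\item[(c)] There is a point $z^*$ such that, if $U$ is an open set meeting $J(f)$ and $K\subset\C\setminus\{z^*\}$ is compact, then $f^n(U)\supset K$ for all large $n$.
\item[(d)] The set $A(f)$ is completely invariant, $\partial A(f)=J(f)$, and $A(f)\cap J(f)\neq\emptyset$.
\item[(e)] If $f^m(p)=p$ and $\lambda=(f^m)'(p)$ satisfies $|\lambda|>1$, then there is an entire function $L$ with $L(0)=p$, $L'(0)\neq0$ and $L(\lambda w)=f^m(L(w))$, for $w\in\C$.
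\end{itemize}
\end{thma}

We call $L$ a \emph{Poincar\'e function} at $p$. Near $p$, the symbol $L^{-1}$ denotes the branch that sends $p$ to $0$.

If the inequality in (\ref{level}) holds for one value of $n$, then it holds for all larger values, by the maximum principle. Hence each set $\{z:\ell(z)\leq j\}$ is open. In other words $\ell$ is upper semicontinuous, and so it is bounded above on compact sets. It is also clear that $\ell(f(z))=\ell(z)+1$.

\section{Commuting functions shift the levels uniformly}
\label{S1}
For a bounded domain $G$, let $T(G)$ be the union of $G$ and the bounded components of its complement. This is a bounded simply connected domain. If $u$ is entire and non-constant, then $u(T(G))\subset T(u(G))$, since $u$ is an open map. Hence
\begin{equation}
\label{fill}
T(u(T(G)))=T(u(G)).
\end{equation}
Our first lemma is a form of a classical result of Bohr. We include the proof because it matters that the constant does not depend on $u$.

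\begin{lemma}
\label{round}
Let $u$ be a non-constant entire function, and let $r>0$. Suppose that either $M(r,u)\geq2|u(0)|$ or $0\in T(u(D_r))$. Then $D_{M(r,u)}\subset T(u(D_{16r}))$.
\end{lemma}
\begin{proof}
Put $\rho=\max_{|z|=r}|u(z)-u(0)|$. Either hypothesis gives $|u(0)|\leq\rho$. Hence $M(r,u)\leq2\rho$, and $D_{M(r,u)}$ lies in the disc of radius $3\rho$ about $u(0)$.

Let $\psi:D_1\to T(u(D_{16r}))$ be a Riemann map with $\psi(0)=u(0)$. By Schwarz's lemma, $u(D_r)\subset\psi(D_{1/16})$. So $\rho\leq\frac{16}{225}|\psi'(0)|$, by the Koebe growth theorem. By the Koebe one-quarter theorem, $\psi(D_1)$ contains the disc about $u(0)$ of radius $|\psi'(0)|/4>3\rho$.
\end{proof}

For the rest of this section, $f$ and $g$ are commuting {\tef}s. We put
\[
\Phi=f\circ g,\qquad \Sigma=\{f^m\circ g^n : m,n\geq0\}.
\]
Any {\tef} $u$ satisfies $M(r,u)/r\to\infty$ and $M(2r,u)/M(r,u)\to\infty$ as $r\to\infty$. So, by Lemma~\ref{round}, we can fix $R$ such that, for $r\geq R$, we have $M(r,\Phi)>r$,
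\begin{equation}
\label{R1}
D_{16r}\subset T(f(D_r))\cap T(g(D_r)),
\end{equation}
and
\begin{equation}
\label{R2}
D_{32M(r,\Phi)}\subset T(\Phi(D_{32r})).
\end{equation}
In this section $\ell$ denotes the level function of $\Phi$, defined with this value of $R$.

\begin{lemma}
\label{levels}
For each $u\in\Sigma$ there is $\kappa\in\Z$ such that
\[
\ell(z)+\kappa-3\leq\ell(u(z))\leq\ell(z)+\kappa+3,\qfor z\in\C.
\]
\end{lemma}
\begin{proof}
For $u\in\Sigma$, put $B(u)=T(u(D_R))$, and let $G_n=B(\Phi^n)$. By (\ref{fill}),
\begin{equation}
\label{action}
B(v\circ u)=T(v(B(u))),\qfor u,v\in\Sigma.
\end{equation}
It follows from (\ref{R1}) by induction that $B(u)\supset D_R$ for all $u\in\Sigma$, and that $G_n\supset D_{256^nR}$. In particular $0\in B(u)$ and $B(u\circ\Phi)\supset T(u(D_{16R}))$. Lemma~\ref{round} now gives
\begin{equation}
\label{sandwich}
B(u)\subset D_{M(R,u)}\subset B(u\circ\Phi),\qfor u\in\Sigma.
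\end{equation}

Define
\[
\ell'(z)=\inf\{j\in\Z:\Phi^n(z)\in G_{n+j}\text{ for all large }n\}.
\]
Since $G_1\supset D_{32R}$, we see from (\ref{R2}) that $G_n\subset D_{M^n(R,\Phi)}\subset G_{n+1}$. Hence
\begin{equation}
\label{compare}
\ell\leq\ell'\leq\ell+1.
\end{equation}

The lemma is trivial for the identity, so suppose that $u\in\Sigma$ is not the identity. Then $M(R,u)>R$, by (\ref{R1}). Let $\kappa\geq1$ be the least integer with $M(R,u)\leq M(R,\Phi^\kappa)$. By (\ref{sandwich}), $B(u)\subset G_{\kappa+1}$ and $G_{\kappa-1}\subset B(u\circ\Phi)$. We apply $\Phi^n$ to the first inclusion and $\Phi^{n-1}$ to the second. Since $u$ commutes with $\Phi$, we obtain from (\ref{action}) that
\begin{equation}
\label{trap}
G_{n+\kappa-2}\subset B(u\circ\Phi^n)\subset G_{n+\kappa+1},\qfor n\geq1.
\end{equation}

Suppose that $\ell'(z)\leq j$. Then, for large $n$,
\[
\Phi^n(u(z))=u(\Phi^n(z))\in u(G_{n+j})\subset B(u\circ\Phi^{n+j})\subset G_{n+j+\kappa+1}.
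\]
Hence $\ell'(u(z))\leq\ell'(z)+\kappa+1$.

For the other direction, choose $v\in\Sigma$ and $N\in\N$ with $v\circ u=\Phi^N$. (It is for this step that we work with $\Phi$ rather than with $f$ or $g$.) Suppose that $\ell'(u(z))\leq j$. Then, by (\ref{trap}), for large $n$,
\[
u(\Phi^n(z))\in G_{n+j}\subset B(u\circ\Phi^{n+j-\kappa+2}).
\]
Applying $v$ and using (\ref{action}), we find that $\Phi^{n+N}(z)\in G_{n+N+j-\kappa+2}$. Hence $\ell'(z)\leq\ell'(u(z))-\kappa+2$. The lemma follows from these two estimates and (\ref{compare}).
\end{proof}

Let $\PP(f,g)$ be the family of all univalent functions $\sigma:U\to\C$, where $U$ is a domain, such that $v\circ\sigma=u$ in $U$ for some $u,v\in\Sigma$.

\begin{lemma}
\label{pseudo}
The family $\PP(f,g)$ is a pseudogroup that satisfies the hypotheses of Theorem~\ref{T4}, case {\rm(i)}, for the function $\Phi$. Moreover, $J(f)\subset J(\Phi)$.
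\end{lemma}
\begin{proof}
The family is closed under restriction and inversion, and contains the univalent restrictions of $\Phi$. If $v\circ\sigma=u$ and $v'\circ\sigma'=u'$, then, since $\Sigma$ is commutative,
\[
(v\circ v')\circ(\sigma'\circ\sigma)=v\circ u'\circ\sigma=u'\circ u
\]
wherever $\sigma'\circ\sigma$ is defined. So $\PP(f,g)$ is a pseudogroup. Applying Lemma~\ref{levels} to both sides of $v\circ\sigma=u$ gives (\ref{shift}) with $C=6$.

Lemma~\ref{levels} also shows that $f^{-1}(A(\Phi))=A(\Phi)$. Since $f$ is continuous and open, it follows from Theorem~A(d) that $f^{-1}(J(\Phi))=J(\Phi)$. So $f$ maps $F(\Phi)$ into itself, and $F(\Phi)\subset F(f)$ by Montel's theorem.
\end{proof}

\section{There are no symmetries close to the identity}
\label{S2}
In this section we prove Theorem~\ref{T4}, treating both cases together. In case (i), $\ell$ is the level function of $f$. In case (ii) we redefine $\ell$ to be $0$ on $J(f)$ and $-\infty$ on $F(f)$. Put $X=\{z:\ell(z)>-\infty\}$, so that $X=A(f)$ in case (i) and $X=J(f)$ in case (ii). In both cases the following hold.
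\begin{itemize}
\item[(P1)] The function $\ell$ is upper semicontinuous, and $\ell\circ f=\ell+c$ for a constant $c$.
\item[(P2)] Every element of $\PP$ satisfies (\ref{shift}), with the same $C$.
\item[(P3)] We have $\partial X=J(f)$, and $X\cap J(f)$ is infinite and has empty interior.
\end{itemize}
Property (P3) comes from Theorem~A. In case (i) we use that $A(f)\cap J(f)$ is non-empty and invariant and contains no periodic points, while periodic points are dense in $J(f)$.

Suppose, for a contradiction, that maps $\sigma_k\in\PP$, none of which is the identity, tend to the identity locally uniformly in a domain $U$ that meets $J(f)$. We pass to subsequences without comment.

\begin{lemma}
\label{moves}
The maps $\sigma_k$ and the domain $U$ can be chosen so that $U$ contains a repelling periodic point $p$ with $\sigma_k(p)\neq p$ for all $k$.
\end{lemma}
\begin{proof}
Let $q\in U$ be a repelling periodic point, with period $m$, multiplier $\lambda$ and Poincar\'e function $L$. If $\sigma_k(q)\neq q$ for infinitely many $k$, then we take $p=q$. So suppose that $\sigma_k(q)=q$ for all $k$.

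Choose $\delta>0$ such that $L$ is univalent in $D_{2\delta}$ and $L(D_{2\delta})\subset U$. For large $k$, the map $s_k=L^{-1}\circ\sigma_k\circ L$ is defined in $D_\delta$ and fixes $0$. By Schwarz's lemma, $|s_k(w)-w|\leq\epsilon_k|w|$ in $D_\delta$, where $\epsilon_k\to0$.

Let $p=L(w_1)$ be a second repelling periodic point, with $0<|w_1|<\delta$. The points $\lambda^{-n}w_1$ accumulate at $0$, so there is $n_k\geq0$ such that $s_k$ does not fix $\lambda^{-n_k}w_1$. Put $t_k(w)=\lambda^{n_k}s_k(\lambda^{-n_k}w)$. Then $t_k(w_1)\neq w_1$, and $|t_k(w)-w|\leq\epsilon_k|w|$ in $D_\delta$. For large $k$ the map $L\circ t_k\circ L^{-1}$, defined in $L(D_\delta)$, is the conjugate of $\sigma_k$ by a univalent restriction of $f^{mn_k}$, and so it belongs to $\PP$. These maps tend to the identity and do not fix $p$.
\end{proof}

From now on $p$ is the point given by Lemma~\ref{moves}, and $m$, $\lambda$ and $L$ are its period, its multiplier and a Poincar\'e function. Put $\tilde\ell=\ell\circ L$ and $\tilde X=L^{-1}(X)$. By (P1), $\tilde\ell$ is upper semicontinuous and
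\begin{equation}
\label{scaling}
\tilde\ell(\lambda w)=\tilde\ell(w)+mc,\qfor w\in\C.
\end{equation}
By (P3), $\tilde X\neq\emptyset$.

\begin{lemma}
\label{lines}
After replacing $L(w)$ by $L(\omega w)$, for some $\omega$ with $|\omega|=1$, the set $\tilde X$ is invariant under all real translations.
\end{lemma}
\begin{proof}
For some $\delta>0$ and all large $k$, the map $s_k=L^{-1}\circ\sigma_k\circ L$ is defined in $D_\delta$. Put $d_k=s_k(0)$. Then $d_k\neq0$, $d_k\to0$ and, by Schwarz's lemma,
\[
|s_k(w)-w-d_k|\leq\epsilon_k|w|,\qfor w\in D_\delta,
\]
where $\epsilon_k\to0$. Let $\theta_k=(\epsilon_k+|d_k|)^{1/2}$, let $n_k$ be the least integer with $|\lambda^{n_k}d_k|\geq\theta_k$, and put $c_k=\lambda^{n_k}d_k$. Since $|d_k|\leq\theta_k^2$, we have $n_k\to\infty$. Also $\theta_k\leq|c_k|<|\lambda|\theta_k$, so $c_k\to0$ and $\epsilon_k\leq\theta_k|c_k|$. After rotating the variable $w$, we may assume that $c_k/|c_k|\to1$. The map $t_k(w)=\lambda^{n_k}s_k(\lambda^{-n_k}w)$ satisfies
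\begin{equation}
\label{step}
|t_k(w)-w-c_k|\leq\theta_k|c_k||w|,\qfor |w|<\delta|\lambda|^{n_k}.
\end{equation}

Fix $x>0$ and $w_1\in\C$. We must show that $w_1\in\tilde X$ if and only if $w_1+x\in\tilde X$. Choose $w_0\in\tilde X$ and $\rho>|w_0|+|w_1|+x$, and put $N_k=\lfloor x/|c_k|\rfloor$. Let $k$ be large and let $w\in D_\rho$. It follows from (\ref{step}) by induction that, for $0\leq j\leq N_k$, the iterate $t_k^j(w)$ is defined, lies in $D_{\rho+x+1}$, and satisfies
\[
|t_k^j(w)-w-jc_k|\leq j\theta_k|c_k|(\rho+x+1)\leq\theta_kx(\rho+x+1).
\]
Hence the univalent maps $\tau_k=t_k^{N_k}$ tend to $w\mapsto w+x$ uniformly in $D_\rho$. By Hurwitz's theorem, $\tau_k^{-1}(w_0)\to w_0-x$ and $\tau_k^{-1}(w_1+x)\to w_1$.

The map $\sigma_k^{N_k}$ is defined in $L(\lambda^{-n_k}D_\rho)$ and belongs to $\PP$. So, by (P2) and (\ref{scaling}), there is $\kappa_k\in\Z$ such that
\begin{equation}
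\label{shift2}
\tilde\ell(w)+\kappa_k-C\leq\tilde\ell(\tau_k(w))\leq\tilde\ell(w)+\kappa_k+C,\qfor w\in D_\rho.
\end{equation}
Let $K$ be an upper bound for $\tilde\ell$ in $D_{\rho+x+1}$. Taking $w=w_0$, and then $w=\tau_k^{-1}(w_0)$, in (\ref{shift2}) gives $|\kappa_k|\leq K+C-\tilde\ell(w_0)$. Thus the sequence $(\kappa_k)$ is bounded.

If $w_1\in\tilde X$, then (\ref{shift2}) shows that $\tilde\ell(\tau_k(w_1))$ is bounded below. So $w_1+x\in\tilde X$, by upper semicontinuity. In the same way, if $w_1+x\in\tilde X$, then $\tilde\ell(\tau_k^{-1}(w_1+x))$ is bounded below, and so $w_1\in\tilde X$.
\end{proof}

\begin{lemma}
\label{finiteorder}
The function $L$ has finite order.
\end{lemma}
\begin{proof}
Let $Y=L^{-1}(X\cap J(f))$. Since $L$ is continuous and open, (P3) shows that $Y=\tilde X\cap\partial\tilde X$ and that $Y$ has empty interior. It is non-empty, by Picard's theorem. By Lemma~\ref{lines}, $Y=\R+iQ$, where $Q\subset\R$ is non-empty and has empty interior. In particular, every connected subset of $Y$ lies in a horizontal line.

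The set $Q$ contains some $y\neq0$. In case (i) this holds because $p\notin A(f)$, so that $0\notin Q$. In case (ii) it holds because otherwise $J(f)$ would contain an isolated arc through $p$. Now $\lambda Y=Y$, so the line $\lambda^{-1}(\R+iy)$ is horizontal. Hence $\lambda$ is real, and $\lambda^{-n}y\in Q$ for all $n\in\N$.

Let $x_0\in\R$ be such that $a=L(x_0)$ is not a critical value of $L$, and let $w_0$ be any point with $L(w_0)=a$. In a small square $S$ centred at $x_0$, with sides parallel to the axes, there is a univalent map $\tau$ with $\tau(x_0)=w_0$ and $L\circ\tau=L$. Then $\tau(Y\cap S)\subset Y$. So, for large $n$, $\tau$ maps the segment $S\cap(\R+i\lambda^{-n}y)$ into a horizontal line, and hence $\operatorname{Im}\tau'=0$ on this segment. On each vertical cross-section of $S$, the zeros of the real-analytic function $\operatorname{Im}\tau'$ therefore accumulate at an interior point. Thus $\operatorname{Im}\tau'=0$ throughout $S$, and $\tau(w)=\alpha w+\beta$ with $\alpha$ real and non-zero.

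By the identity theorem, $L(\alpha w+\beta)=L(w)$ for all $w\in\C$. If $|\alpha|\neq1$, then every orbit under one of $\tau$ and $\tau^{-1}$ converges to the fixed point of $\tau$, and $L$ is constant. So $\alpha=\pm1$ and $w_0=\beta\pm x_0$. If $\alpha=1$, then $\beta$ is a period of $L$ or is zero. Any two values of $\beta$ for which $\alpha=-1$ differ by a period of $L$. Hence $L^{-1}(a)$ lies in at most two cosets of a discrete subgroup of $\C$. It follows that $L$ has $O(r^2)$ $a$-points in $D_r$, all of them simple.

The set $L(\R)$ is uncountable and $L$ has only countably many critical values, so this holds for two different values of $a$. By Nevanlinna's second fundamental theorem \cite[Chapter 2]{Hay}, $L$ has finite order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Lemma~\ref{finiteorder} contradicts the known fact that a Poincar\'e function of a {\tef} has infinite order. We recall the reason. Let $K>1$. By Lemma~\ref{round} and the maximum principle, and since $f^m$ is transcendental,
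\[
M(16|\lambda|r,L)=M(16r,f^m\circ L)\geq M(M(r,L),f^m)\geq M(r,L)^K,\qfor\text{large }r.
\]
Iterating this inequality shows that the order of $L$ is at least $\log K/\log(16|\lambda|)$. Since $K$ is arbitrary, we have the required contradiction.
\end{proof}

We also need Theorem~\ref{T4} in the following form.

\begin{lemma}
\label{stationary}
Let $f$ and $\PP$ be as in Theorem~\ref{T4}. If maps $\sigma_k\in\PP$ converge locally uniformly to a non-constant function in a domain that meets $J(f)$, then the sequence $(\sigma_k)$ is eventually constant in that domain.
\end{lemma}
\begin{proof}
The limit is univalent, by Hurwitz's theorem. So, for large $k$, the maps $\sigma_{k+1}^{-1}\circ\sigma_k$ are defined in a fixed disc centred at a point of $J(f)$, and they tend to the identity there. Now apply Theorem~\ref{T4} and the identity theorem.
\end{proof}

\section{There is a common iterate}
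\label{S3}
We start with a local observation. Suppose that $u$ is a non-constant entire function that commutes with $f$, and that $q$ is a repelling fixed point of $f$ with multiplier $\lambda$. Let $d$ be the local degree of $u$ at $q$. Then $u(q)$ is fixed by $f$, and comparing leading terms in $f\circ u=u\circ f$ shows that its multiplier is $\lambda^d$. Let $L$ and $L_1$ be Poincar\'e functions of $f$ at $q$ and $u(q)$. The germ $\gamma=L_1^{-1}\circ u\circ L$ satisfies $\gamma(\lambda w)=\lambda^d\gamma(w)$, so it is a monomial of degree $d$. By the identity theorem there is $\mu\neq0$ such that
\begin{equation}
\label{monomial}
u(L(w))=L_1(\mu w^d),\qfor w\in\C.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}]
An entire function has the same escaping set and the same periodic points as each of its iterates. So (a) implies (b) and (c). Each of (b) and (c) implies (d), since $f$ has repelling periodic points.

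Suppose that (d) holds for the point $q$. We are free to replace $f$ and $g$ by iterates, so we may assume that $f(q)=q$. The points $g^n(q)$ are repelling fixed points of $f$. Infinitely many terms of this sequence lie in some disc, and this disc contains only finitely many fixed points of $f$. So some $p=g^N(q)$ is periodic under $g$, and we may assume that $g(p)=p$.

Let $\lambda=f'(p)$, and let $L$ be a Poincar\'e function of $f$ at $p$. We apply the observation above at $p$, with $u=g$ and $L_1=L$. Here $\lambda^d=\lambda$, so $d=1$. Thus there is $\mu\neq0$ such that
\begin{equation}
\label{linear}
(f^m\circ g^n)(L(w))=L(\lambda^m\mu^nw),\qfor m,n\geq0,\ w\in\C.
\end{equation}
Replacing $f$ by a further iterate, we may assume that $|\lambda\mu|>1$. Then $p$ is a repelling fixed point of $\Phi=f\circ g$, and so $p\in J(\Phi)$.

For $m\in\Z$, write $m^+=\max\{m,0\}$ and $m^-=\max\{-m,0\}$. By (\ref{linear}), for $m,n\in\Z$ the map $\sigma_{m,n}(z)=L(\lambda^m\mu^nL^{-1}(z))$ satisfies
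\begin{equation}
\label{relation}
f^{m^-}\circ g^{n^-}\circ\sigma_{m,n}=f^{m^+}\circ g^{n^+}.
\end{equation}
So its univalent restrictions belong to $\PP(f,g)$.

Suppose that $\lambda^m\mu^n\neq1$ whenever $(m,n)\neq(0,0)$. Then $\log\lambda$, $\log\mu$ and $2\pi i$ generate an additive subgroup of $\C$ of rank three, which cannot be discrete. Hence there are integers $m_k$ and $n_k$ with $\lambda^{m_k}\mu^{n_k}\neq1$ and $\lambda^{m_k}\mu^{n_k}\to1$. In a fixed neighbourhood of $p$, the maps $\sigma_{m_k,n_k}$ are univalent for large $k$, differ from the identity, and tend to the identity. This contradicts Lemma~\ref{pseudo} and Theorem~\ref{T4}.

Therefore $\lambda^m\mu^n=1$ for some $(m,n)\neq(0,0)$. By (\ref{relation}) and the identity theorem, $f^{m^-}\circ g^{n^-}=f^{m^+}\circ g^{n^+}$. At least one side is transcendental, so neither side is the identity. Hence $m$ and $n$ are non-zero and have opposite signs, and $f^{|m|}=g^{|n|}$. This proves (a).
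\end{proof}

\section{There are only countably many exceptional parameters}
\label{S4}
The proof of Theorem~\ref{T2} uses the following property of the pairs that do not satisfy the conditions of Theorem~\ref{T1}. It applies equally to each iterate of $f$.

\begin{lemma}
\label{multipliers}
Let $f$ and $g$ be commuting {\tef}s with no common iterate, and let $q$ be a repelling fixed point of $f$ with multiplier $\lambda$. Then there is $d\in\N$ such that $f$ has infinitely many fixed points with multiplier $\lambda^d$.
\end{lemma}
\begin{proof}
By Theorem~\ref{T1}, $g^n(q)\to\infty$. The point $g^n(q)$ is fixed by $f$ with multiplier $\lambda^{d_n}$, where $d_n$ is the local degree of $g^n$ at $q$. The sequence $(d_n)$ is non-decreasing, so it is enough to show that it does not tend to infinity.

Let $L$ be a Poincar\'e function of $f$ at $q$, univalent in $D_\delta$, and put
\[
\sigma_n(z)=L\big(e^{2\pi i/d_n}L^{-1}(z)\big),\qfor z\in L(D_\delta).
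\]
By (\ref{monomial}), $g^n\circ\sigma_n=g^n$, so $\sigma_n\in\PP(f,g)$. By Lemma~\ref{pseudo}, $q\in J(f\circ g)$. If $d_n\to\infty$, then the maps $\sigma_n$ tend to the identity and are eventually different from it. This contradicts Theorem~\ref{T4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The function $H(z)=h(z)/z$ is analytic in $\C^*=\C\setminus\{0\}$ and has an essential singularity at infinity. For $a\neq0$, the non-zero fixed points of $ah$ are the solutions of $H(z)=1/a$. The multiplier at such a point is
\begin{equation}
\label{mult}
ah'(z)=1+azH'(z).
\end{equation}
By Lemma~\ref{multipliers}, it is enough to show two things for all but countably many $a$: that $ah$ has a repelling fixed point, and that each multiplier occurs at only finitely many fixed points of $ah$.

For the first of these we adapt the proof of Lappan's five-value theorem \cite{Lap,Zal}. We claim that the functions $z\mapsto H(rz)$, $r\geq1$, do not form a normal family in $\C^*$. Indeed, $H$ is bounded on some sequence $z_k\to\infty$. Normality would then make $H$ uniformly bounded on infinitely many of the circles $|z|=|z_k|$, and hence near infinity by the maximum principle.

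So, by Zalcman's lemma \cite{Zal}, there are $r_k\geq1$, $\zeta_k\to\zeta_0\in\C^*$ and positive numbers $\rho_k\to0$ such that
\[
\phi_k(\zeta)=H\big(r_k(\zeta_k+\rho_k\zeta)\big)
\]
converges locally uniformly to a non-constant entire function $\phi$. Suppose that $a\neq0$ and that $ah$ has no repelling fixed point. By (\ref{mult}), $|zH'(z)|\leq2/|a|$ whenever $H(z)=1/a$. Hence
\[
|\phi_k'(\zeta)|\leq\frac{2\rho_k}{|a|\,|\zeta_k+\rho_k\zeta|},\quad\text{whenever }\phi_k(\zeta)=1/a.
\]
By Hurwitz's theorem, $\phi$ has no simple $1/a$-points. A non-constant entire function has at most two such values \cite[Chapter 2]{Hay}. So $ah$ has a repelling fixed point for all but at most two values $a\neq0$.

For the second statement, let $\Omega$ be the set of $\omega\in\C^*$ such that $H(\omega z)=H(z)$ for all $z\in\C^*$. The Laurent series of $H$ shows that $\Omega$ is finite. Let $V$ be the set of pairs $(z,w)\in\C^*\times\C^*$ such that
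\[
H(z)=H(w),\qquad zH'(z)=wH'(w)\neq0,\qquad w/z\notin\Omega.
\]
Near a point $(z_0,w_0)\in V$, the first equation takes the form $w=\tau(z)$, with $\tau$ analytic. Since $H'(z)=H'(\tau(z))\tau'(z)$, the second equation becomes $z\tau'(z)=\tau(z)$. If this held identically, then we would have $\tau(z)=\omega z$ with $\omega=w_0/z_0$. By the identity theorem this would give $\omega\in\Omega$, which is excluded. So every point of $V$ is isolated, and $V$ is countable.

Now suppose that $1/a$ is not a critical value of $H$, and is not of the form $H(z)$ with $(z,w)\in V$. This excludes only countably many $a$. If $z$ and $w$ are non-zero fixed points of $ah$ with the same multiplier, then (\ref{mult}) shows that $w/z\in\Omega$. So each multiplier occurs only finitely often, as required.
\end{proof}

\section{Functions with the same Julia set}
\label{S5}
In this section we prove Theorem~\ref{T3}. Write $J=J(f)$, and let $\PP$ be the pseudogroup of all univalent maps $\sigma:U\to\C$ with $\sigma^{-1}(J)=U\cap J$. It satisfies case (ii) of Theorem~\ref{T4}, and it contains the univalent restrictions of every $g\in\mathcal{G}$.

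\begin{proof}[Proof of Theorem~\ref{T3}(a)]
Suppose that $g_k\to g$ locally uniformly, where $g_k,g\in\mathcal{G}$. Choose $z\in J$ with $g'(z)\neq0$. For large $k$, the functions $g_k$ are univalent in a fixed disc about $z$. By Lemma~\ref{stationary} and the identity theorem, $g_k=g$ for large $k$. Thus every point of $\mathcal{G}$ is isolated. The space of entire functions is separable and metrisable, so $\mathcal{G}$ is countable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(b)]
After passing to iterates, $f$ and $g$ have a common fixed point $p$, with $\lambda=f'(p)$ of modulus greater than one. Since $p\in J(g)$, we have $\mu=g'(p)\neq0$. Let $L$ be a Poincar\'e function of $f$ at $p$, and put $\gamma=L^{-1}\circ g\circ L$. In a fixed disc about $0$, the maps $\gamma_k(w)=\lambda^k\gamma(\lambda^{-k}w)$ converge to $w\mapsto\mu w$. The maps $L\circ\gamma_k\circ L^{-1}$ belong to $\PP$. By Lemma~\ref{stationary}, $\gamma_k(w)=\mu w$ for large $k$, and so $\gamma(w)=\mu w$. Hence $f$ and $g$ commute near $p$, and therefore everywhere. The result follows from Theorem~\ref{T1}.
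\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(c)]
Replacing $g$ by an iterate, we may assume that $g$ has a repelling fixed point $p$, with multiplier $\mu$. We use the following consequence of linearisation at $p$ and the Koebe distortion theorem. Suppose that $\phi_k:D_1\to\C$ are univalent, with $\phi_k(0)=p$ and $\phi_k'(0)\to0$. Fix a small $\epsilon>0$, and choose $m_k$ with $\epsilon\leq|\mu^{m_k}\phi_k'(0)|<\epsilon|\mu|$. Then $m_k\to\infty$, and along a subsequence the maps
\[
\psi_k=g^{m_k}\circ\phi_k
\]
are univalent in $D_{1/4}$ and converge there to a univalent map.

Let $P$ be the closure of the union of the singular orbits of $f$. It contains the singular values of every iterate of $f$. Since $f$ is hyperbolic, there are $\delta,\rho>0$ with $\operatorname{dist}(P,J)\geq\delta$ and $P\subset D_\rho$.

Suppose first that $f^k(p)\to\infty$. Write $f^k(p)=e^{\zeta_k}$, and put $r_k=\operatorname{Re}\zeta_k-\log\rho$, so that $r_k\to\infty$. On each component of $\{z:|f^k(z)|>\rho\}$, the function $f^k$ is a universal covering of $\{z:|z|>\rho\}$; see \cite[Section 2]{EL}. So, for large $k$, there is a univalent map $\phi_k:D_1\to\C$ with $\phi_k(0)=p$ and
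\[
f^k(\phi_k(\zeta))=\exp(\zeta_k+r_k\zeta).
\]
By Theorem~A(c) and the Koebe one-quarter theorem, $\phi_k'(0)\to0$. Now $\psi_k(\zeta)\in J$ if and only if $\exp(\zeta_k+r_k\zeta)\in J$. Hence, along a subsequence, the maps
\[
z\mapsto\psi_k\big(\psi_k^{-1}(z)+2\pi i/r_k\big)
\]
are defined in a fixed disc about $p$ and belong to $\PP$. They differ from the identity and tend to it, contrary to Theorem~\ref{T4}.

Therefore there are $n_k\to\infty$ such that $x_k=f^{n_k}(p)$ converges to some $x\in J$. The disc of radius $\delta$ about $x_k$ does not meet $P$. So there is a univalent map $\phi_k:D_1\to\C$ with $\phi_k(0)=p$ and $f^{n_k}(\phi_k(\zeta))=x_k+\delta\zeta$. As before, $\phi_k'(0)\to0$. Pass to a subsequence along which $(\psi_k)$ converges and both $(n_k)$ and $(m_k)$ are strictly increasing. The maps $z\mapsto\psi_k((z-x_k)/\delta)$ belong to $\PP$ and converge near $x$ to a non-constant function. By Lemma~\ref{stationary}, they coincide for large $k$.

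Near $p$, the inverses of these maps are $f^{n_k}\circ g^{-m_k}$, where $g^{-1}$ is the branch that fixes $p$. So, for large $k$,
\[
f^{n_k}\circ g^{m_{k+1}-m_k}=f^{n_{k+1}}
\]
near $p$, and hence in the whole plane.
\end{proof}

\end{document}
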